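\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\id}{\mathrm{id}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\tr}{\mathbin{\triangleright}}

\title[The critical decay of the masses]{KAM for weakly interacting particles: the critical decay of the masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
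We construct full-dimensional KAM tori for infinitely many particles with all-to-all interactions, assuming only that the masses satisfy $\sum_j\sqrt{m_j}\,\log^{20}j<\infty$. Earlier results required decay faster than every power. We also show that a system of coupled rotators has no KAM torus when $\sum_j\sqrt{m_j}=\infty$. For masses $m_j=j^{-p}$, the KAM theorem therefore holds if and only if $p>2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The first constructions of full-dimensional invariant tori in infinite-dimensional Hamiltonian systems, due to Fr\"ohlich, Spencer and Wayne \cite{FSW} and to P\"oschel \cite{Po90}, concern short range interactions. Dolgopyat, Fayad and Paradela \cite{DFP} recently treated a long range situation, in which every pair of particles interacts with a strength proportional to the product of the two masses. The acceleration of a particle then does not become small with its mass. They proved that full-dimensional tori exist when the masses decay exponentially. Cong, Ding, Zhang and Zhao \cite{CDZZ} weakened the decay to $\exp(-\log^{\varsigma}j)$ with $\varsigma>2$. Their motivation was Kuksin's question \cite[Problem 7.1]{Ku}, posed for PDEs, of whether polynomial decay is possible.

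In this paper we show that polynomial decay is possible for long range particle systems, and we determine the critical exponent.

\subsection{Main results: informal statements}
Let $m_1\ge m_2\ge\dots>0$ be summable. Particle $j$ has an angle $\varphi_j$ and an action $m_jJ_j$. We write $u\cdot v=\sum_jm_ju_jv_j$ and consider
\begin{equation}\label{eq:pair}
H_\xi=\xi\cdot J+\sum_jm_jP_j(\varphi_j,J_j)+\varepsilon\sum_{i<j}m_im_jP_{ij}(\varphi_i,\varphi_j,J_i,J_j).
\end{equation}
The functions $P_j$, $P_{ij}$ are real-analytic and bounded by one on a fixed complex domain, and $P_j=O(J_j^2)$. A \emph{KAM torus} is an invariant Lagrangian graph over all the angles on which the flow is conjugate to a translation (Definition \ref{def:torus}).

\begin{thmx}[Full-dimensional KAM tori]\label{thm:A}
Assume that
\begin{equation}\label{eq:suff}
\sum_j\sqrt{m_j}\,\log^{20}(j+2)<\infty,
\end{equation}
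and let $a<b$. If $|\varepsilon|$ is small enough, then $H_\xi$ has a real-analytic KAM torus for uncountably many $\xi\in[a,b]^\N$. The torus is $O(\varepsilon)$-close to $\{J=0\}$ and its frequency is $O(\varepsilon)$-close to $\xi$, uniformly in $j$.
\end{thmx}

Apart from the logarithm, \eqref{eq:suff} cannot be weakened. This is seen on the mean field rotators
\begin{equation}\label{eq:rot}
H_\xi=\xi\cdot J+\frac12J\cdot J+\varepsilon\sum_{i<j}m_im_j\cos(\varphi_i-\varphi_j).
\end{equation}

\begin{thmx}[Absence of KAM tori]\label{thm:B}
If $\sum_j\sqrt{m_j}=\infty$, then \eqref{eq:rot} has no KAM torus, for any $\varepsilon>0$ and any bounded $\xi$.
\end{thmx}

Thus, for summable power laws $m_j=j^{-p}$, \emph{the conclusion of Theorem \ref{thm:A} holds for all Hamiltonians \eqref{eq:pair} if and only if $p>2$.} We have not optimized the exponent $20$, and we do not know whether $\sum_j\sqrt{m_j}<\infty$ alone is sufficient.

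The precise version of Theorem \ref{thm:A} is Theorem \ref{thm:main}. It allows several degrees of freedom per particle, many-body interactions, and perturbations depending on $\xi$.

\subsection{Infinite couplings of non-degenerate Hamiltonians}
The parameter $\xi$ is not needed when the uncoupled systems have twist. Let $(\varphi_j,I_j)\in\mathbb T^N\times\mathbb R^N$, with symplectic form $\sum_jm_j\,dI_j\wedge d\varphi_j$, and let
\begin{equation}\label{eq:coupling}
H=\sum_jm_jh_j(\varphi_j,I_j)+\varepsilon\sum_{i<j}m_im_jV_{ij}(\varphi_i,\varphi_j,I_i,I_j).
\end{equation}
We take $h_j$ and $V_{ij}$ real-analytic and uniformly bounded for $|\operatorname{Im}\varphi|<\sigma_*$, $|I|<\rho_*$. We assume property \textbf{P1} of \cite{DFP}: for some $\gamma,\tau>0$, all $j$ and all $l\in\mathbb Z^N\setminus\{0\}$,
\begin{equation}\label{eq:P1}
h_j=\langle\xi_j^0,I_j\rangle+\tfrac12\langle A_jI_j,I_j\rangle+O(|I_j|^3),\qquad
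|\langle l,\xi^0_j\rangle|\ge\gamma|l|_1^{-\tau},\qquad \sup_j\|A_j^{-1}\|<\infty.
\end{equation}

\begin{thmx}[Infinite couplings]\label{thm:C}
Assume \eqref{eq:suff} and \eqref{eq:P1}, and let $r>0$. If $|\varepsilon|$ is small enough, then \eqref{eq:coupling} has uncountably many real-analytic full-dimensional invariant tori in $\{\sup_j|I_j|<r\}$. On each of them the flow is conjugate to a translation with rationally independent frequencies.
\end{thmx}

\subsection{Organization of the article}
\begin{itemize}
\item \textbf{Statements.} Sections \ref{sec:notation} and \ref{sec:main} contain the definitions and the abstract theorems.
\item \textbf{Non-KAM set.} Section \ref{sec:converse} proves the converse theorem.
\item \textbf{Comparison.} Section \ref{sec:comparison} describes the method and its relation to earlier work.
\item \textbf{Construction of the tori.} Section \ref{sec:functional} develops a calculus of majorants. Section \ref{sec:KAM} contains the iteration, and Section \ref{sec:measure} the choice of the frequencies.
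\item \textbf{Particle systems.} Section \ref{sec:particles} proves Theorems \ref{thm:A} and \ref{thm:C}.
\end{itemize}

\section{Notation, phase space and perturbations}\label{sec:notation}

\subsection{Notations}
We fix $N\in\N=\{1,2,\dots\}$ and $\sigma\in(0,1]$. The letters $C,c$ denote positive constants that depend only on $N$ and $\sigma$. Given $a<b$, we put $\mathcal I=[a,b]^N$ and $\lambda=b-a$. For a non-negative sequence $w$, a finite set $B\subset\N$ and any $E\subset\N$, we write
\[
w_B=\prod_{j\in B}w_j,\qquad \Sigma(w)=\sum_j\sqrt{w_j}\,\log^{20}(j+2),\qquad \den(E)=\sup_{t\in\N}\frac{|E\cap[1,t]|}{t}.
\]
The set function $\den$ is countably subadditive.

\subsection{Phase space}
Let $\ell_\infty$ be the space of bounded sequences in $\mathbb C^N$, normed by the supremum $|\cdot|_\infty$ of all coordinates, and let $\ell_\infty^{\mathbb R}$ be its real subspace. For $\rho\in(0,1]$ set
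\[
\mathcal Q_{\rho,\sigma}=\{(\varphi,J)\in\ell_\infty\times\ell_\infty\colon|\operatorname{Im}\varphi|_\infty<\sigma,\ |J|_\infty<\rho\}.
\]
A function is \emph{periodic} if it is unchanged when $2\pi$ times a bounded integer sequence is added to $\varphi$. The masses are always positive and summable, and $u\cdot v=\sum_jm_j\langle u_j,v_j\rangle$. The symplectic form is $\sum_jm_j\,dJ_j\wedge d\varphi_j$, so that Hamilton's equations are
\[
\dot\varphi_j=m_j^{-1}\partial_{J_j}H,\qquad \dot J_j=-m_j^{-1}\partial_{\varphi_j}H.
\]

\begin{defn}[KAM torus]\label{def:torus}
A \emph{KAM torus} with frequency $\omega\in\ell_\infty^{\mathbb R}$ is the graph of a bounded periodic $C^1$ map $\mathcal J:\ell^{\mathbb R}_\infty\to\ell^{\mathbb R}_\infty$ with two properties.
\begin{itemize}
\item The form $\mathcal J\cdot d\varphi$ is closed.
\item There is a periodic Lipschitz map $u:\ell^{\mathbb R}_\infty\to\ell^{\mathbb R}_\infty$, with $\id+u$ onto, such that
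$\varphi(t)=\theta+t\omega+u(\theta+t\omega)$, $J(t)=\mathcal J(\varphi(t))$
is a solution for every $\theta$.
\end{itemize}
\end{defn}

Neither $\mathcal J$ nor $u$ is required to be small.

\subsection{Perturbations}
\begin{defn}[Long range perturbations]\label{def:class}
Let $w$ be non-negative and summable. The class $\mathcal P_{w,\rho,\sigma}$ consists of the sums $P=\sum_AP_A$ over finite non-empty sets $A\subset\N$, where $P_A$ is holomorphic and periodic on $\mathcal Q_{\rho,\sigma}$, depends only on $(\varphi_j,J_j)_{j\in A}$, and satisfies
\begin{equation}\label{eq:class}
\sup|P_A|\le m_j\,w_{A\setminus\{j\}}\qquad\text{for every }j\in A.
\end{equation}
When $P$ depends on a parameter $\xi$ in an open set $O\subset\ell_\infty$, we require that each $P_A$ be holomorphic and satisfy \eqref{eq:class} on $\mathcal Q_{\rho,\sigma}\times O$.
\end{defn}

The same definitions apply when the particles are indexed by a subset $S\subset\N$.

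\begin{rem}
Both sums in \eqref{eq:pair} satisfy \eqref{eq:class} with $w=m$. A function in the unit ball of the space $\mathcal Y_{\beta,\rho,\sigma,O}$ of \cite{DFP} satisfies $\sup|P_A|\le m_{\max A}^{1-\beta}m_A^\beta$. For non-increasing masses this gives \eqref{eq:class} with $w_j=m_j^\beta$. Hence Theorem \ref{thm:main} covers the Hamiltonians of \cite[Theorem 3.1]{DFP}.
\end{rem}

\section{Main results for abstract normal forms}\label{sec:main}

We consider Hamiltonians
\begin{equation}\label{eq:H}
H_\xi=\xi\cdot J+P_h+\varepsilon\widetilde P,\qquad P_h,\widetilde P\in\mathcal P_{w,\rho,\sigma},\qquad P_h=O(|J|_\infty^2).
\end{equation}

\begin{thm}[Full-dimensional KAM tori]\label{thm:main}
Let $w$ be non-increasing with $\Sigma(w)<\infty$, let $a<b$ and let $0<\delta\le1/2$. There is a non-empty set $\mathcal O\subset\mathcal I^\N$, depending only on $N,\sigma,w,a,b,\delta$, with the following property. Put
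\begin{equation}\label{eq:eps0}
\varepsilon_0=c\,\delta^C\rho^2\min(1,\lambda)^2\exp\big(-\delta^{-C}\Sigma(w)\big).
\end{equation}
Let $\omega\in\mathcal O$ and let $H_\xi$ be as in \eqref{eq:H}, where $P_h,\widetilde P$ may depend on $\xi\in O=\{|\xi-\omega|_\infty<\delta\lambda\}$. Then for $|\varepsilon|<\varepsilon_0$ there are $\xi_\varepsilon\in O$ and a holomorphic symplectic map $\Phi_\varepsilon:\mathcal Q_{\rho/2,\sigma/2}\to\mathcal Q_{\rho,\sigma}$, with $\Phi_\varepsilon-\id$ periodic, such that
\[
H_{\xi_\varepsilon}\circ\Phi_\varepsilon=\mathrm{const}+\omega\cdot J+O(|J|_\infty^2).
\]
They are holomorphic in $\varepsilon$ and satisfy
\begin{equation}\label{eq:close}
|\xi_\varepsilon-\omega|_\infty\le\delta\lambda|\varepsilon|/\varepsilon_0,\qquad \sup|\Phi_\varepsilon-\id|_\infty\le|\varepsilon|/\varepsilon_0.
\end{equation}
If $P_h,\widetilde P$ and $\varepsilon$ are real, then so are $\xi_\varepsilon$ and $\Phi_\varepsilon$, and $\Phi_\varepsilon(\ell_\infty^{\mathbb R}\times\{0\})$ is a KAM torus with frequency $\omega$ and $\operatorname{Lip}u\le1/2$.
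\end{thm}

\subsection{Measure estimates}
The set $\mathcal O$ comes close to every point of $\mathcal I^\N$. Moreover, most points can be moved into $\mathcal O$ by slightly changing a small proportion of their coordinates.

\begin{thm}\label{thm:freq}
The set $\mathcal O$ in Theorem \ref{thm:main} can be chosen so that its elements have rationally independent coordinates and the following hold.
\begin{enumerate}
\item For every $\xi\in\mathcal I^\N$ there are uncountably many $\omega\in\mathcal O$ with $|\omega-\xi|_\infty<\delta\lambda$.
\item For every $\xi$ in a subset of $\mathcal I^\N$ of product probability at least $1-\delta$, there is $\omega\in\mathcal O$ with
\[
|\omega-\xi|_\infty<\delta\lambda\qquad\text{and}\qquad\den\{j\colon\omega_j\ne\xi_j\}\le\delta.
\]
\end{enumerate}
\end{thm}

\subsection{The converse theorem}
\begin{thm}\label{thm:converse}
Let $N=1$, $\varepsilon>0$ and $\xi\in\ell_\infty^{\mathbb R}$. Suppose that \eqref{eq:rot} has a KAM torus, and that all the velocities $\xi_j+\mathcal J_j(\varphi)$ lie in an interval of length $D$. Put $\Lambda=1+2\operatorname{Lip}u$. Then
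\begin{equation}\label{eq:nec}
\sum_j\sqrt{m_j}\le D\sqrt{2\Lambda/\varepsilon}.
\end{equation}
Moreover, for all $i\ne j$,
\begin{equation}\label{eq:gaps}
D\,|\omega_i-\omega_j|\ge\frac{\varepsilon(m_i+m_j)}\Lambda,\qquad
|\xi_i-\xi_j|+2\sup|\mathcal J|_\infty\ge\sqrt{\frac{\varepsilon(m_i+m_j)}\Lambda}.
\end{equation}
\end{thm}

Theorem \ref{thm:B} follows from \eqref{eq:nec}. By \eqref{eq:gaps}, the frequency of a KAM torus satisfies $\inf_{j\ge2}|\omega_1-\omega_j|>0$, and this condition defines a set of product measure zero. The same holds for the parameter $\xi$ if $2\sup|\mathcal J|_\infty<\sqrt{\varepsilon m_1/\Lambda}$. For KAM tori, this confirms the prediction made on heuristic grounds in \cite[Section 4]{DFP}. It also shows that some change of $\xi$ is unavoidable in Theorem \ref{thm:freq}(2).

\begin{rem}
Theorem \ref{thm:A} is equally sharp when all $P_j$ vanish. With $\bar m=\sum_km_k$, take
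\[
P_{ij}=\cos(\varphi_i-\varphi_j)+\frac{J_i^2}{2(\bar m-m_i)}+\frac{J_j^2}{2(\bar m-m_j)}.
\]
These functions are uniformly bounded. In the variables $(\varphi,\varepsilon J)$, the equations of \eqref{eq:pair} are those of \eqref{eq:rot} with coupling $\varepsilon^2$.
\end{rem}

\section{The non-KAM set: proof of Theorem \ref{thm:converse}}\label{sec:converse}

The resonance between particles $i$ and $j$ has width about $\sqrt{\varepsilon(m_i+m_j)}$, so \eqref{eq:nec} is what Chirikov's overlap criterion \cite{Ch} suggests. The proof uses the classical fact that orbits on an invariant Lagrangian graph minimize the action (see \cite{MMS,Ma}). We compare an orbit with the two curves obtained by making one of the particles $i,j$ follow the other.

\subsection*{Minimality}
Let $p=\xi+\mathcal J$, and let $V$ be the last term of \eqref{eq:rot}. Since $p\cdot d\varphi$ is closed, it equals $d\mathcal S$ for $\mathcal S(\varphi)=\int_0^1p(t\varphi)\cdot\varphi\,dt$. Let $e_k$ be the $k$-th unit vector. By periodicity of $p$,
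\[
\mathcal S(\varphi+2\pi e_k)-\mathcal S(\varphi)=2\pi m_k\bar p_k,\qquad \bar p_k=\frac1{2\pi}\int_0^{2\pi}p_k(\tau e_k)\,d\tau.
\]
The function $\mathcal S_0=\mathcal S-\bar p\cdot\varphi$ is invariant under each translation $2\pi e_k$, and it is Lipschitz for the norm $\sum_km_k|\varphi_k|$. It is therefore periodic and bounded.

The energy $E=\frac12p\cdot p+V$ is constant. Indeed, closedness gives $p\cdot(Dp\,v)=(Dp\,p)\cdot v$, and invariance of the graph gives $(Dp\,p)\cdot v=-dV(v)$. For a $C^1$ curve $\gamma$ in $\ell_\infty^{\mathbb R}$, we thus have
\[
\mathcal L(\gamma):=\tfrac12\dot\gamma\cdot\dot\gamma-\bar p\cdot\dot\gamma-V(\gamma)+E
=\frac d{dt}\mathcal S_0(\gamma)+\tfrac12(\dot\gamma-p(\gamma))\cdot(\dot\gamma-p(\gamma)).
\]
Hence $\int_0^T\mathcal L\,dt\ge-2\sup|\mathcal S_0|$ for every curve, while $\int_0^T\mathcal L\,dt\le2\sup|\mathcal S_0|$ for orbits on the torus.

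\subsection*{Merging two particles}
Let $\varphi(t)$ be an orbit on the torus, and put $\psi=\varphi_i-\varphi_j$. Define $\varphi'$ by replacing the $j$-th coordinate with $\varphi_i$, and $\varphi''$ by replacing the $i$-th coordinate with $\varphi_j$. Then
\[
\frac{m_i\mathcal L(\varphi')+m_j\mathcal L(\varphi'')}{m_i+m_j}-\mathcal L(\varphi)
=m_im_j\left(\frac{\bar p_i-\bar p_j}{m_i+m_j}\,\dot\psi-\varepsilon(1-\cos\psi)\right),
\]
because the kinetic terms and the interactions with all other particles cancel. Since $u$ is bounded, integration gives
\begin{equation}\label{eq:merge}
\frac{(\bar p_i-\bar p_j)(\omega_i-\omega_j)}{m_i+m_j}\,T\ge\varepsilon\int_0^T(1-\cos\psi)\,dt-O(1),
\end{equation}
uniformly in $T$ and in the orbit.

Take the orbits with $\theta=\tau e_i$, $0\le\tau\le2\pi$. For fixed $t$, the function $\tau\mapsto\psi$ is $\Lambda$-Lipschitz and has total increment $2\pi$. Therefore
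\[
2\pi=\int_0^{2\pi}(1-\cos\psi)\,\partial_\tau\psi\,d\tau\le\Lambda\int_0^{2\pi}(1-\cos\psi)\,d\tau.
\]
Averaging \eqref{eq:merge} over $\tau$ and letting $T\to\infty$, we obtain
\begin{equation}\label{eq:repulsion}
(\bar p_i-\bar p_j)(\omega_i-\omega_j)\ge\varepsilon(m_i+m_j)/\Lambda.
\end{equation}

\subsection*{Conclusion}
Both $\bar p_k$ and $\omega_k$ are averages of $p_k$, so \eqref{eq:repulsion} implies \eqref{eq:gaps}. For the same reason, the points $z_k=(\bar p_k+\omega_k)/2$ lie in an interval of length $D$. The two factors in \eqref{eq:repulsion} have the same sign, and hence
\[
|z_i-z_j|\ge\sqrt{\varepsilon(m_i+m_j)/\Lambda}\ge\sqrt{\varepsilon/(2\Lambda)}\,\big(\sqrt{m_i}+\sqrt{m_j}\big).
\]
Arrange $z_1,\dots,z_n$ in increasing order and add these inequalities over consecutive points. Letting $n\to\infty$ gives \eqref{eq:nec}. \qed

\section{Main novelties and comparison with earlier work}\label{sec:comparison}

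The works \cite{Po90,DFP,CDZZ} impose a lower bound on each small divisor and use that bound at every step. The constructions of Bourgain \cite{Bo} and Cong \cite{Co} for the NLS equation also rest on a Diophantine condition, and that of Corsi, Gentile and Procesi \cite{CGP} on a Bryuno condition. When the decay is polynomial, the loss allowed by such a bound is a fixed power of the weight of the monomial, which is too much to pay infinitely often. For the NLS equation, Tong and Li \cite{TL} have shown that a Diophantine condition of Bourgain's type does not by itself ensure the persistence of polynomially decaying tori. Our proof departs from this approach in three ways.

\begin{itemize}
\item \emph{Resonant terms are kept.} At step $n$ we remove only the terms whose divisor is larger than about $2^{-n}$. In the natural units of the next step, a surviving term is at most about four times larger. For random frequencies, it survives that step with probability about one half. The sum of the \emph{square roots} of the coefficients is therefore roughly preserved on average, and we use it as our norm. The logarithm in \eqref{eq:suff} turns this balance into decay.

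\item \emph{Majorants depend only on the leading digits of the frequencies.} The coefficients of the Hamiltonian are correlated with the divisors. We dominate the errors created at step $k$ by series that depend on the frequencies only up to precision $2^{-k}$. The remaining digits are independent of these series.

\item \emph{Resonant frequencies are discarded one at a time.} By Theorem \ref{thm:converse}, independent identically distributed frequencies almost surely fail. We draw more frequencies than are needed, and discard those whose majorant becomes too large. The majorants are valid for every subsystem, so the remaining frequencies can be distributed among the particles afterwards.
\end{itemize}

Several of these ingredients have precedents. Keeping resonant modes and rescaling is the basis of Koch's renormalization \cite{Ko}. Slowly convergent KAM schemes are due to R\"ussmann \cite{Ru}; see also \cite{Po11}. Fractional moments of small denominators were introduced in localization theory by Aizenman and Molchanov \cite{AM}. They are combined with successive conjugations by Imbrie \cite{Im}, and used for one normal form step in \cite{TL}. The parameter $\xi$ is treated by the counterterm method of Moser \cite{Mo} and Herman \cite{Fe}. Discarding part of a random sample is the alteration method \cite{AS}. The scaled phase space and the long range setting are those of \cite{DFP}.

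\begin{rem}
Our set $\mathcal O$ is defined by a recursion, and is less explicit than the Diophantine sets of \cite{DFP,CDZZ}. We do not claim that it contains those sets, or that $\xi_\varepsilon$ is Lipschitz in $\omega$. Our results do not address Kuksin's problem for PDEs.
\end{rem}

\section{Functional setting}\label{sec:functional}

\subsection{Series and majorants}
To each $q\ge0$ we attach variables $y_q=(\varphi_q,J_q,\eta_q)\in\mathbb C^{3N}$. The variable $\eta$ will be a correction to the frequency. The index $0$ is a placeholder for the particle on which a force acts. A \emph{monomial} is an expression
\[
\nu=e^{i\langle l,\varphi\rangle}J^\alpha\eta^\beta
\]
with $l,\alpha,\beta$ finitely supported. The pairing $\langle\cdot,\cdot\rangle$ involves no masses. We call $l$ the \emph{mode} of $\nu$, and we set $d(\nu)=|l|_1+|\alpha|_1+|\beta|_1$. We denote by $\bar\nu$ the largest $q$ such that $y_q$ occurs in $\nu$, with $\bar\nu=0$ for $\nu=1$.

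Let $W:\{0,1,\dots\}\to[1,\infty)$ be non-decreasing, and let $0<s\le1$. For a series $F=\sum_\nu F_\nu\nu$ define
\begin{equation}\label{eq:norm}
\|F\|_{s,W}=\sum_\nu|F_\nu|^{1/2}e^{sd(\nu)/2}\,W(\bar\nu).
\end{equation}
This quantity is subadditive, submultiplicative and homogeneous of degree $1/2$. We omit $W$ when it is fixed. We have $|F|\le\|F\|_s^2$ on the domain
\[
\mathcal D_s=\{|\operatorname{Im}\varphi|_\infty<s,\ |J|_\infty<e^s,\ |\eta|_\infty<e^s\}.
\]

For $j\ge0$, let $F[j]$ be the series obtained by substituting $y_j$ for $y_0$. If $\nu$ has mode $l$, we write $l[j]$ for the mode of $\nu[j]$. Thus $l[0]=l$ and $|l[j]|_1\le|l|_1$. For two series, $f\ll F$ means that $|f_\nu|\le F_\nu$ for all $\nu$.

A \emph{majorant} is a family $F=(F_j)_{j\ge0}$ of series with non-negative coefficients. We set $\|F\|_s=\sup_j\|F_j\|_s$. A \emph{field} on $S\subset\N$ is a family $f=(f_j)_{j\in S}$, where $f_j$ consists of $3N$ series in the variables $(y_q)_{q\in S}$. We write $f\ll F$ if, for every $j\in S$, each component of $f_j$ is $\ll F_j[j]$. If $\|F\|_s<\infty$, such a field is a holomorphic map on $\mathcal D_s$, and $|f|_\infty\le\|F\|_s^2$ there.

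\subsection{The composition operator}
Let $F,U$ be majorants. To define $(F\tr U)_j$, put $V_0=U_j$ and $V_q=U_q[q]$ for $q\ge1$. Then replace each monomial $\nu$ of $F_j$ by the non-negative series
\begin{equation}\label{eq:subst}
e^{i\langle l,\varphi\rangle}\prod_{q\ge0}\prod_{\iota=1}^Ne^{|l_{q\iota}|V_q}(J_{q\iota}+V_q)^{\alpha_{q\iota}}(\eta_{q\iota}+V_q)^{\beta_{q\iota}}-\nu.
\end{equation}
Let $\mathcal U(F)$ be the limit of the increasing sequence given by $U^{(0)}=0$ and $U^{(k+1)}=F+F\tr U^{(k)}$. By monotone convergence, it solves $U=F+F\tr U$.

\begin{lem}\label{lem:calculus}
Let $0<s<s+h\le1$, let $\|F\|_{s+h}<\infty$, and let $f\ll F$.
\begin{enumerate}
\item If $\|U\|_s\le h/4$, then
\[
\|F\tr U\|_s\le\frac4h\|F\|_{s+h}\|U\|_s.
\]
If moreover $u\ll U$, then $f\circ(\id+u)-f\ll F\tr U$ and $Df\,u\ll F\tr U$.
\item If $\|F\|_{s+h}\le h/8$, then $\|\mathcal U(F)\|_s\le2\|F\|_{s+h}$. In that case the flow $\id+u_t$ of $f$ is defined on $\mathcal D_s$ for $|t|\le1$, the equation $g=-f\circ(\id+g)$ has a solution on $\mathcal D_s$, and $u_t,g\ll\mathcal U(F)$.
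\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $\vartheta=\|U\|_s$ and $d=d(\nu)$, and expand \eqref{eq:subst}. The series $V_q$ appears only if $y_q$ occurs in $\nu$, so the substitution $[q]$ introduces no index larger than $\bar\nu$. The weight $W$ of a term of the expansion is therefore at most $W(\bar\nu)$ times the product of the weights of the monomials of $U$ that it uses.

The product in \eqref{eq:subst} has $d$ factors of the form $e^{V_q}$, $J_{q\iota}+V_q$ or $\eta_{q\iota}+V_q$. Each multiplies the termwise sum in \eqref{eq:norm} by at most $\sum_{k\ge0}\vartheta^k\le1+2\vartheta$. Hence \eqref{eq:subst} has norm at most $e^{sd/2}W(\bar\nu)(e^{2\vartheta d}-1)$. By convexity, $e^{2\vartheta d}-1\le(4\vartheta/h)e^{hd/2}$, and the estimate follows.

Each component of $f_j$ can be written as $\sum_\nu c_\nu\,\nu[j]$ with $|c_\nu|\le F_{j,\nu}$. Since $V_0[j]=V_j$, the series $\nu[j]\circ(\id+u)-\nu[j]$ is dominated by the image of \eqref{eq:subst} under $[j]$. So is its part linear in $u$. This proves both dominations.

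(2) Part (1) and induction give $\|U^{(k)}\|_s\le2\|F\|_{s+h}$ for all $k$. On $\mathcal D_{s+h/2}$ we have $|f|_\infty\le h^2/64$ and, by Cauchy's estimate, $\|Df\|\le h/32$. Hence the iterations
\[
u_t\mapsto\int_0^tf\circ(\id+u_\tau)\,d\tau,\qquad g\mapsto-f\circ(\id+g),
\]
started at zero, converge uniformly on $\mathcal D_s$. By (1), every iterate is $\ll\mathcal U(F)$. The coefficients of a series are integrals of its sum over a product of circles, so they converge too. By dominated convergence, the limits are sums of series $\ll\mathcal U(F)$.
\end{proof}

\subsection{The majorant of the new error}
For a mode $l\ne0$, let $n(l)$ be the number of its non-zero entries, and put
\[
D_l=\sum_{k\ge0}\Big(\frac1{16\,n(l)^2}\sum_{l_{q\iota}\ne0}\eta_{q\iota}\Big)^k,\qquad D_0=1.
\]
Given a majorant $M$, let $F$ be obtained by multiplying each monomial of $M$ by $D_l$, where $l$ is its mode. In particular $M\ll F$. Define
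\begin{equation}\label{eq:N}
U=\mathcal U(F),\qquad F'=U\tr F+(F+U\tr F)\tr U,\qquad \mathcal N(M)=2F'+(F+2F')\tr U.
\end{equation}
None of these operations refers to the value of the index $j$. Thus there is a single Borel map $\mathcal R$ such that
\begin{equation}\label{eq:symmetry}
\mathcal N(M)_j=\mathcal R\big(M_j,(M_q)_{q\ge1}\big)\qquad\text{for all }j\ge0.
\end{equation}

\begin{lem}\label{lem:N}
Let $0<4h<s\le1$ and $\|M\|_s\le\mu\le h/200$. Then
\[
\|F\|_s\le2\mu,\qquad\|U\|_{s-h}\le4\mu,\qquad\|\mathcal N(M)\|_{s-4h}\le208\,\mu^2/h.
\]
\end{lem}

\begin{proof}
Multiplication by $D_l$ does not change $\bar\nu$, and it multiplies the norm of $\nu$ by at most $\sum_k(e^{1/2}/4)^k<2$. This gives the bound on $F$, and Lemma \ref{lem:calculus}(2) gives the bound on $U$. Lemma \ref{lem:calculus}(1) then yields, in turn,
\begin{align*}
\|U\tr F\|_{s-2h}&\le32\mu^2/h,&\|F+U\tr F\|_{s-2h}&\le3\mu,\\
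\|F'\|_{s-3h}&\le(32+48)\mu^2/h,&\|F+2F'\|_{s-3h}&\le3\mu,
\end{align*}
and finally $\|\mathcal N(M)\|_{s-4h}\le(160+48)\mu^2/h$.
\end{proof}

\section{KAM for full-dimensional tori}\label{sec:KAM}

\subsection{Inductive step}
Fix $S\subset\N$ and masses $(m_j)_{j\in S}$. A field $X$ on $S$ is \emph{Hamiltonian on $\mathcal D_s$} if
\[
X_j=m_j^{-1}(\partial_{J_j}P,-\partial_{\varphi_j}P,0)
\]
for a series $P$ with $\sum_\nu|P_\nu|e^{sd(\nu)}<\infty$. The \emph{order} of a term of $X$ is the degree in $J$ of the monomial of $P$ from which it comes.

Let $\Omega$ be a bounded real sequence, and let $L=(\Omega+\eta,0,0)$ be the field of $(\Omega+\eta)\cdot J$. We call a mode $l$ \emph{resonant} if
\[
l\ne0\quad\text{and}\quad|\langle l,\Omega\rangle|<\Delta|l|_1^3,\qquad\text{where }\Delta=144N^2.
\]
Let $\Pi X$ be the sum of all terms of $X$ of order at least two, together with the resonant terms of order at most one.

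\begin{prop}\label{prop:step}
Let $M,s,h,\mu$ be as in Lemma \ref{lem:N}, and let $X\ll M$ be Hamiltonian on $\mathcal D_s$. There are a map $g(\eta)$, a map
\[
\phi(\varphi,J,\eta)=\big(\varphi+u(\varphi,\eta),\ J+v(\varphi,\eta)+B(\varphi,\eta)J,\ \eta\big)
\]
that is symplectic for each $\eta$, and a Hamiltonian field $X'\ll\mathcal N(M)$, such that on $\mathcal D_{s-4h}$
\begin{equation}\label{eq:step}
\big(\phi^*(L+X)\big)(\varphi,J,\eta+g(\eta))=(L+\Pi X+X')(\varphi,J,\eta).
\end{equation}
On $\mathcal D_{s-h}$, the quantities $|g|_\infty$, $|u|_\infty$, $|v|_\infty$ and $\|B\|$ are at most $16\mu^2$. If $X=\Pi X$, then $g=0$, $\phi=\id$ and $X'=0$.
\end{prop}

\begin{proof}
We use the majorants in \eqref{eq:N}. Write $X=\Pi X+\overline X+Y$, where $\overline X$ consists of the terms of order at most one with mode zero. Since $X$ is Hamiltonian, $\overline X=(z(\eta),0,0)$ for some $z$.

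\emph{The cohomological equation.} Let $Y_l$ be the part of $Y$ with mode $l$, and set
\[
G=\sum_l\frac{Y_l}{i\langle l,\Omega+\eta\rangle}.
\]
We claim that $G\ll F$. Write a component of $Y_j$ as $\sum_\nu c_\nu\,\nu[j]$ with $|c_\nu|\le M_{j,\nu}$, where the sum runs over monomials whose mode $l$ is such that $l'=l[j]$ is neither zero nor resonant. Then $|\langle l',\Omega\rangle|\ge1$ and $n(l)\le|l'|_1+2N\le3N|l'|_1$. Consequently
\[
\frac{|l'_{q\iota}|}{|\langle l',\Omega\rangle|}\le\frac1{\Delta|l'|_1^2}\le\frac1{16\,n(l)^2}.
\]
The geometric series for $1/\langle l',\Omega+\eta\rangle$ is therefore $\ll D_l[j]$, which proves the claim.

The field $G$ is Hamiltonian and has order at most one. Its flow $\phi^t=\id+u_t$ is thus symplectic and has the stated form. Lemma \ref{lem:calculus} gives $u_t\ll U$ for $|t|\le1$. We take $\phi=\phi^1$.

\emph{The new error term.} With the convention $[G,V]=DV\,G-DG\,V$, we have $[G,L]=-Y$ and $\frac d{dt}(\phi^t)^*L=-(\phi^t)^*Y$. Hence $\phi^*(L+X)=L+\overline X+\Pi X+E$, where
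\[
E=(\phi^*X-X)-\int_0^1\big((\phi^t)^*Y-Y\big)\,dt.
\]
For any $V\ll F$, the formula $(\phi^t)^*V=(V+Du_{-t}\,V)\circ\phi^t$ and Lemma \ref{lem:calculus} give $(\phi^t)^*V-V\ll F'$. Therefore $E\ll2F'$.

\emph{Correction of the frequency.} Lemma \ref{lem:calculus}(2), applied to the field $(0,0,z(\eta))\ll F$, gives $g$ with $g(\eta)=-z(\eta+g(\eta))$ and $(0,0,g)\ll U$. Substituting $\eta+g(\eta)$ for $\eta$ turns $L+\overline X$ into $L$. Thus \eqref{eq:step} holds with
\[
X'=(\Pi X+E)\circ\big(\id+(0,0,g)\big)-\Pi X\ll2F'+(F+2F')\tr U.
\]
The left side of \eqref{eq:step} is the field of the transformed Hamiltonian, which is a composition of absolutely convergent series. Hence $X'$ is Hamiltonian. The bounds on $g,u,v$ follow from $\|U\|_{s-h}^2\le16\mu^2$, and the bound on $B$ from Cauchy's estimate. If $X=\Pi X$, then $G=0$ and $z=0$.
\end{proof}

\subsection{The inductive constants}
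Let $w$ be any non-negative sequence with $\Sigma(w)<\infty$. Let $\kappa\le c$ be the reciprocal of an integer. For $n\ge1$ put
\begin{gather*}
\mu_n=\kappa\,n^{-7.4},\qquad r_n=\kappa\lambda\,2^{-n},\qquad s_n=\frac\sigma6\big(4+n^{-0.02}\big),\qquad h_n=\frac{s_n-s_{n+1}}5,\\
W_n(q)=\max\big(1,\ n^{-19}\log^{20}q\big)\quad(q\ge1),\qquad W_n(0)=1.
\end{gather*}
Since $h_n\ge cn^{-1.02}$, we have $\mu_n\le h_n/200$ for small $\kappa$. We write $\|\cdot\|_{(n)}=\|\cdot\|_{s_n,W_n}$. We denote by $\|\cdot\|_{(n)}^+$ the same sum with the extra factor $(1+d(\nu))^3$.

Divide $\mathcal I$ into $Z_n=(2^n/\kappa)^N$ cubes of side $r_n$, called \emph{$n$-cells}. These partitions are nested. For a sequence $x=(x_q)_{q\ge0}$ in $\mathcal I$, let $x_q^{(n)}$ be the centre of the $n$-cell containing $x_q$. Finally, put $t_n=Z_n^2$.

\subsection{The recursion for the majorants}
For $j\ge0$, let $\Res_{n,j}$ be the projection onto the monomials whose mode $l$ satisfies
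\begin{equation}\label{eq:res}
|\langle l[j],x^{(n)}\rangle|\le3\Delta|l|_1^3\,r_n\qquad\text{and}\qquad
\begin{cases}l[j]\ne0&\text{if }j<t_n,\\ l\ne0&\text{if }j\ge t_n.\end{cases}
\end{equation}
The second case will make all large indices behave like the index $0$.

The recursion starts from the series
\[
\Gamma=\sum_{B\subset\N\text{ finite}}w_B\sum_\nu(1+d(\nu))\,e^{-\sigma d(\nu)}\,\nu,
\]
where the inner sum runs over the monomials in the variables $y_q$ with $q\in B\cup\{0\}$. Since $s_1=5\sigma/6$,
\begin{equation}\label{eq:Gamma}
1\le\|\Gamma\|_{(1)}^+\le\sum_BC^{|B|+1}\prod_{q\in B}\sqrt{w_q}\,W_1(q)\le Ce^{C\Sigma(w)}.
\end{equation}
Set $Q_j^1=(\kappa^2/\|\Gamma\|_{(1)}^+)^2\,\Gamma$ for all $j\ge0$. For $n\ge1$ define
\begin{align}
\widetilde M_j^n&=\sum_{k\le n}\Big(\frac kn\Big)^{19}Q_j^k+\sum_{k<n}4^{n-k}\Big(\frac nk\Big)^{19}\Res_{n,j}Q_j^k,\label{eq:Mtilde}\\
M_j^n&=\begin{cases}\widetilde M_j^n&\text{if }\|\widetilde M_j^n\|_{(n)}\le\mu_n,\\0&\text{otherwise,}\end{cases}
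\qquad\qquad Q^{n+1}=2^{21}\mathcal N(M^n).\label{eq:M}
\end{align}
In the second case of \eqref{eq:M} we say that $j$ \emph{fails at step $n$}. The set of \emph{good indices} is
\[
\mathcal G(x)=\{j\ge1\colon j\text{ fails at no step}\}.
\]

The recursion involves no Hamiltonian and no masses. The majorants $Q^n$, $\widetilde M^n$ and $M^n$ are Borel functions of $x^{(n)}$. By \eqref{eq:symmetry}, their components with $j\ge1$ do not depend on $x_0$, and so neither does $\mathcal G(x)$.

\begin{lem}\label{lem:Q}
For every $x$ and every $k\ge1$, we have $\|Q^k\|_{(k)}^+\le C\kappa^2k^{-10.72}$.
\end{lem}

\begin{proof}
For $k=1$ the norm equals $\kappa^2$. Let $k=n+1$. By construction $\|M^n\|_{(n)}\le\mu_n$. Also $s_{n+1}=s_n-5h_n$ and $W_{n+1}\le W_n$. Lemma \ref{lem:N} gives
\[
\|Q^{n+1}\|_{(n+1)}^+\le Ch_n^{-3}\|\mathcal N(M^n)\|_{s_n-4h_n,W_n}\le Ch_n^{-4}\mu_n^2\le C\kappa^2n^{4.08-14.8}.\qedhere
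\]
\end{proof}

\subsection{Initialization and convergence of the scheme}
\begin{prop}\label{prop:KAM}
Let $S\subset\mathcal G(x)$ and $\omega=(x_j)_{j\in S}$. Let $H_\xi$ be a Hamiltonian \eqref{eq:H} with particles indexed by $S$, where $P_h,\widetilde P$ do not depend on $\xi$. Assume that
\begin{equation}\label{eq:small}
|\varepsilon|<c\,\kappa^{10}\rho^2\min(1,\lambda)^2e^{-C\Sigma(w)}.
\end{equation}
Then there are $\zeta$ with $|\zeta|_\infty\le\kappa\lambda$, and a holomorphic symplectic map $\Phi:\mathcal Q_{\rho/2,\sigma/2}\to\mathcal Q_{\rho,\sigma}$ with $\Phi-\id$ periodic and bounded by $C\kappa^2$, such that
\[
H_{\omega+\zeta}\circ\Phi=\mathrm{const}+\omega\cdot J+O(|J|_\infty^2).
\]
The pair $(\zeta,\Phi)$ is holomorphic in $\varepsilon$ and in any parameter on which $P_h,\widetilde P$ depend holomorphically. It is real for real data, and it equals $(0,\id)$ when $\varepsilon=0$.
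\end{prop}

\begin{proof}
Let $\theta^2$, with $0<\theta\le1/e$, be the right side of \eqref{eq:small}, and put $\rho_n=\theta\rho\,2^{1-n}n^{-19}$. At step $n$ we measure $J$ in units of $\rho_n$, the frequency correction in units of $r_n$, and time in units of $1/r_n$. The unperturbed field is then $L^n=(\omega/r_n+\eta,0,0)$. We write $\Pi_n$ for the projection $\Pi$ associated with $\Omega=\omega/r_n$.

\emph{Initialization.} In the units of step $1$, the field of $H_{\omega+r_1\eta}$ is $L^1+X^1$, where $X^1$ has Hamiltonian
\[
(r_1\rho_1)^{-1}(P_h+\varepsilon\widetilde P)(\varphi,\rho_1J).
\]
Let $j\in A$. By \eqref{eq:class} and Cauchy's estimate, the coefficient of $e^{i\langle l,\varphi\rangle}J^\alpha$ in $P_A(\varphi,\rho_1J)$ is at most $m_jw_{A\setminus\{j\}}e^{-\sigma|l|_1}\theta^{|\alpha|_1}$ in absolute value. Only terms with $|\alpha|_1\ge2$ occur in $P_h$, and $|\varepsilon|<\theta^2$. Hence each component of $X_j^1$ is $\ll C\theta(r_1\rho)^{-1}\Gamma[j]$. By \eqref{eq:Gamma}, a suitable choice of the constants in \eqref{eq:small} gives $X^1\ll Q^1$.

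\emph{Rescaling.} Let $\mathcal S_{k,n}$ denote the passage from the units of step $k$ to those of step $n\ge k$. It maps $L^k$ to $L^n$. It multiplies a term of order $p$ and of degree $p'$ in $\eta$ by
\begin{equation}\label{eq:scaling}
\Big(\frac{r_n}{r_k}\Big)^{p'-1}\Big(\frac{\rho_n}{\rho_k}\Big)^{p-1}\le
\begin{cases}(k/n)^{19}&\text{if }p\ge2,\\4^{n-k}(n/k)^{19}&\text{if }p\le1.\end{cases}
\end{equation}
For $n=k+1$ this factor is at most $2^{21}$.

\emph{Induction.} Put $T^1=X^1$. Suppose that $X^n\ll M^n$. Proposition \ref{prop:step}, with $s=s_n$, $h=h_n$, $\mu=\mu_n$ and $W=W_n$, gives $g_n$, $\phi_n$ and $X'$. Define
\[
T^{n+1}=\mathcal S_{n,n+1}X'\ll Q^{n+1},\qquad X^{n+1}=T^{n+1}+\mathcal S_{n,n+1}\Pi_nX^n.
\]
To close the induction, we check that $T^k\ll Q^k$ for all $k\le n$ implies $X^n\ll M^n$. The projections commute with the rescalings, and $\Pi_{k+1}\Pi_k=\Pi_{k+1}$. Therefore
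\[
X^n=T^n+\sum_{k<n}\mathcal S_{k,n}\Pi_{n-1}T^k.
\]
By \eqref{eq:scaling}, the first sum in \eqref{eq:Mtilde} dominates $T^n$ together with the terms of order at least two that come from $k<n$. Now let $\nu$ be a monomial of $Q_j^k$, with mode $l$. If $\nu[j]$ occurs in a term of order at most one of $(\Pi_{n-1}T^k)_j$, then $l[j]$ is non-zero, is supported in $S$, and satisfies
\[
|\langle l[j],x^{(n)}\rangle|\le\Delta|l|_1^3\,r_{n-1}+|l|_1r_n\le3\Delta|l|_1^3\,r_n.
\]
So $\Res_{n,j}$ keeps $\nu$, and these terms are dominated by the second sum in \eqref{eq:Mtilde}. Thus $X^n\ll\widetilde M^n$. No index in $S$ fails, so $X^n\ll M^n$.

\emph{Convergence.} Identity \eqref{eq:step} relates the parameter $\eta$ at step $n+1$ to the parameter
\[
\chi_n(\eta)=\eta/2+g_n(\eta/2)
\]
at step $n$. The map $\chi_n$ sends the closed unit ball into itself, and its Lipschitz constant there is at most $\frac12+16\mu_n^2\le\frac34$. Hence the limits $\eta^n=\lim_{k\to\infty}\chi_n\circ\dots\circ\chi_k(0)$ exist and satisfy $\eta^n=\chi_n(\eta^{n+1})$. Set $\zeta=r_1\eta^1$.

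Evaluate $\phi_n$ at $\eta=\eta^n$ and return to the original units. This gives the symplectic map
\[
\widehat\phi_n(\varphi,J)=\big(\varphi+u_n(\varphi),\ J+\rho_nv_n(\varphi)+B_n(\varphi)J\big).
\]
It is affine in $J$, so it is defined on all of $\mathcal Q_{\rho,2\sigma/3}$. In the norm $\max(|\varphi|_\infty/\sigma,|J|_\infty/\rho)$, both $\widehat\phi_n-\id$ and its derivative are bounded by $C\mu_n^2$ on $\mathcal Q_{0.6\rho,0.6\sigma}$. Since $\sum_n\mu_n^2\le C\kappa^2$ is small, all compositions $\widehat\phi_k\circ\dots\circ\widehat\phi_n$ map $\mathcal Q_{\rho/2,\sigma/2}$ into $\mathcal Q_{0.55\rho,0.55\sigma}$. The maps $\Phi_n=\widehat\phi_1\circ\dots\circ\widehat\phi_n$ converge uniformly there to a holomorphic symplectic map $\Phi$ with $|\Phi-\id|_\infty\le C\kappa^2$.

Let $X_H$ be the vector field of $H_{\omega+\zeta}$. Near $J=0$, the field $\Phi_n^*X_H$ is $L^{n+1}+X^{n+1}$, evaluated at $\eta^{n+1}$ and written in the original units. On $J=0$ it therefore equals $(\omega,0)+O(r_{n+1})$. In the limit,
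\[
X_H(\Phi(\varphi,0))=D\Phi(\varphi,0)(\omega,0).
\]
Since $\Phi$ is symplectic, $H_{\omega+\zeta}\circ\Phi$ and $\omega\cdot J$ have the same differential at every point of $\{J=0\}$. This is the required normal form.

The projections $\Pi_n$ depend only on $\omega$ and are symmetric under $l\mapsto-l$. All series and iterations above converge uniformly in the data. This proves the statements on holomorphy and reality. If $\varepsilon=0$, then inductively every $X^n$ has only terms of order at least two, so $g_n=0$ and $\phi_n=\id$.
\end{proof}

\section{Measure estimates for the set of frequencies}\label{sec:measure}

From now on $x_0,x_1,\dots$ are independent and uniformly distributed in $\mathcal I$. We use Chernoff's bounds: a binomial variable with mean $y$ exceeds $2y$ with probability at most $e^{-y/3}$, and is less than $y/2$ with probability at most $e^{-y/8}$.

\subsection{Most indices are good}
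\begin{lem}\label{lem:fail}
For $0\le j<t_n$, the probability that $j$ fails at step $n$ is at most $C\kappa\,n^{-2.1}$.
\end{lem}

\begin{proof}
If a mode $l$ satisfies \eqref{eq:res}, then $l[j]$ is a non-zero integer vector and $|\langle l[j],x\rangle|\le4\Delta|l|_1^3r_n$. Given $x^{(k)}$, the scalar coordinates of $x$ are independent and uniform in intervals of length $r_k$. Integrating over one coordinate at which $l[j]$ is non-zero gives
\begin{equation}\label{eq:prob}
\mathbb P\big(l\text{ satisfies \eqref{eq:res}}\bigm|x^{(k)}\big)\le C|l|_1^3\,2^{k-n},\qquad
\mathbb P\big(l\text{ satisfies \eqref{eq:res}}\big)\le C|l|_1^3\,\kappa\,2^{-n}.
\end{equation}

Call $\nu$ \emph{low} if $d(\nu)\le n^{0.02}$ and $\bar\nu\le\exp(n^{0.95})$, and \emph{high} otherwise. The low monomials have at most $\exp(Cn^{0.97})$ different modes. By the second bound in \eqref{eq:prob}, the probability that $\Res_{n,j}$ keeps some low monomial is at most
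\[
C\kappa\,n^{0.06}\,2^{-n}\exp(Cn^{0.97})\le C\kappa\,n^{-2.1}.
\]

For a high monomial and $k<n$, we claim that
\begin{equation}\label{eq:gain}
\|\nu\|_{(n)}\le C(k/n)^{19}\|\nu\|_{(k)}.
\end{equation}
If $\bar\nu>\exp(n^{0.95})$, this holds because $W_n(\bar\nu)=(k/n)^{19}W_k(\bar\nu)$. If $d(\nu)>n^{0.02}$, it holds because
\[
e^{-(s_k-s_n)d(\nu)/2}\le\exp\Big(-\frac\sigma{12}\big((n/k)^{0.02}-1\big)\Big)\le C(k/n)^{19}.
\]

Let $\widehat Q_j^k$ be the high part of $Q_j^k$. If $\Res_{n,j}$ keeps no low monomial, then by \eqref{eq:Mtilde} the norm $\|\widetilde M_j^n\|_{(n)}$ is at most
\[
\Xi=\sum_{k\le n}\Big(\frac kn\Big)^{9.5}\|Q_j^k\|_{(n)}+\sum_{k<n}2^{n-k}\Big(\frac nk\Big)^{9.5}\|\Res_{n,j}\widehat Q_j^k\|_{(n)}.
\]
The series $Q_j^k$ is a function of $x^{(k)}$. Hence the first bound in \eqref{eq:prob}, together with \eqref{eq:gain}, gives
\[
\mathbb E\big(\|\Res_{n,j}\widehat Q_j^k\|_{(n)}\bigm|x^{(k)}\big)\le C\,2^{k-n}(k/n)^{19}\|Q_j^k\|_{(k)}^+.
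\]
The factors $2^{n-k}$ and $2^{k-n}$ cancel, which is the reason for the exponent $1/2$ in \eqref{eq:norm}. By Lemma \ref{lem:Q},
\[
\mathbb E\,\Xi\le C\kappa^2n^{-9.5}\sum_kk^{9.5-10.72}\le C\kappa^2n^{-9.5}.
\]
Markov's inequality now gives $\mathbb P(\Xi>\mu_n)\le C\kappa\,n^{-2.1}$.
\end{proof}

\begin{prop}\label{prop:density}
We have $\mathbb E\den(\N\setminus\mathcal G(x))\le C\kappa\log(1/\kappa)$.
\end{prop}

\begin{proof}
Let $E_n'$ be the set of indices $1\le j<t_n$ that fail at step $n$, and $E_n''$ the set of indices $j\ge t_n$ that do. Since $\den(E_n')\le\sum_{j\in E_n'}1/j$, Lemma \ref{lem:fail} gives
\[
\mathbb E\den(E_n')\le C\kappa\,n^{-2.1}(1+\log t_n)\le C\kappa\log(1/\kappa)\,n^{-1.1}.
\]

To treat $E_n''$, fix $(x_q)_{q\ge1}$, and let $\mathcal B_n\subset\mathcal I$ be the set of values of $x_0$ for which the index $0$ fails at step $n$. This set is a union of $n$-cells. By Lemma \ref{lem:fail} and Fubini's theorem, its normalized volume satisfies $\mathbb E|\mathcal B_n|\le C\kappa\,n^{-2.1}$.

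Let $j\ge t_n$. For every $k\le n$ we have $j\ge t_k$, so $\Res_{k,j}$ coincides with $\Res_{k,0}$ evaluated at $x_0=x_j$. Also $Q_j^1=Q_0^1$. By \eqref{eq:symmetry} and induction on $k\le n$, the series $Q_j^k,\widetilde M_j^k,M_j^k$ coincide with $Q_0^k,\widetilde M_0^k,M_0^k$ evaluated at $x_0=x_j$. Consequently
\[
E_n''=\{j\ge t_n\colon x_j\in\mathcal B_n\}.
\]

Consider the event that, for every $t\ge t_n$, each $n$-cell contains at most $2t/Z_n$ of the points $x_1,\dots,x_t$. On this event $\den(E_n'')\le2|\mathcal B_n|$, however $\mathcal B_n$ depends on $x$. Its complement has probability at most
\[
Z_n\sum_{t\ge Z_n^2}e^{-t/(3Z_n)}\le\frac C{Z_n}\le C\kappa\,2^{-n}.
\]
Since $\den\le1$, we get $\mathbb E\den(E_n'')\le C\kappa\,n^{-2.1}$. Summing over $n$ completes the proof.
\end{proof}

\subsection{Construction of the set $\mathcal O$}
Let $w$ and $\delta$ be as in Theorem \ref{thm:main}. Divide $\mathcal I$ into $Z=\lceil2/\delta\rceil^N$ equal cubes, which we call \emph{boxes}. Their side is at most $\delta\lambda/2$. Put $K=16Z^2$, and repeat each weight $K$ times by setting $\widetilde w_i=w_{\lceil i/K\rceil}$. Then
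\[
\Sigma(\widetilde w)\le K(1+\log K)^{20}\Sigma(w)\le\delta^{-C}\Sigma(w).
\]
We run the recursion of Section \ref{sec:KAM} with the weights $\widetilde w$ and with $1/\kappa=\lceil C_1K^2\delta^{-4}\rceil$, where $C_1=C_1(N,\sigma)$ is large. In particular $c\delta^C\le\kappa\le\delta/4$.

Let $\mathcal E$ be the set of sequences $(x_i)_{i\ge1}$ such that:
\begin{enumerate}
\item[(a)] $\den(\N\setminus\mathcal G(x))\le\delta/K$;
\item[(b)] for every $j\ge1$, each box contains at least $8Zj$ of the points $x_1,\dots,x_{Kj}$;
\item[(c)] the scalar coordinates of $x$ are rationally independent.
\end{enumerate}
By Proposition \ref{prop:density} and Markov's inequality, (a) fails with probability at most $CK\delta^{-1}\sqrt\kappa\le\delta/2$. By Chernoff's bound, (b) fails with probability at most $Z\sum_je^{-2Zj}\le1/Z\le\delta/2$. Property (c) holds almost surely. Hence $\mathbb P(\mathcal E)\ge1-\delta$. Define
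\[
\mathcal O=\big\{(x_{\pi(j)})_{j\ge1}\colon x\in\mathcal E,\ \ \pi:\N\to\mathcal G(x)\text{ injective},\ \ \pi(j)\le Kj\text{ for all }j\big\}.
\]

\begin{proof}[Proof of Theorem \ref{thm:freq}]
Rational independence follows from (c).

Let $x\in\mathcal E$ and $\xi\in\mathcal I^\N$. We choose $\pi(1),\pi(2),\dots$ in turn. By (b), there are at least $8j$ indices $i\le Kj$ such that $x_i$ lies in the same box as $\xi_j$. At most $j$ of them are outside $\mathcal G(x)$, at most $j$ are multiples of $K$, and at most $j-1$ have already been used. After removing all of these, at least two choices remain for $\pi(j)$. The points $x_i$ are distinct, so we obtain uncountably many $\omega\in\mathcal O$ with $|\omega-\xi|_\infty\le\delta\lambda/2$. This proves (1).

For (2), let $x\in\mathcal E$ and $\xi_j=x_{Kj}$. Put $\pi(j)=Kj$ whenever $Kj\in\mathcal G(x)$, and choose the other values of $\pi$ as above. By (a), the set of $j$ with $\pi(j)\ne Kj$ has $\den\le\delta$. By Fubini's theorem, the sequences $\xi$ that arise in this way contain a Borel set of product probability at least $\mathbb P(\mathcal E)$.
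\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\omega=(x_{\pi(j)})_j\in\mathcal O$, and give particle $j$ the new label $\pi(j)$. The system is now indexed by $S=\pi(\N)\subset\mathcal G(x)$. Since $w$ is non-increasing and $\pi(j)\le Kj$, we have $w_j\le\widetilde w_{\pi(j)}$. The relabelled perturbations therefore belong to $\mathcal P_{\widetilde w,\rho,\sigma}$. For suitable constants in \eqref{eq:eps0}, the inequality $|\varepsilon|<\varepsilon_0$ implies \eqref{eq:small} for the weights $\widetilde w$.

Freeze the parameter in $P_h,\widetilde P$ at a value $\xi\in O$, and apply Proposition \ref{prop:KAM}. We obtain holomorphic families $\zeta(\varepsilon,\xi)$ and $\Phi(\varepsilon,\xi)$, with $|\zeta|_\infty\le\delta\lambda/4$. By Cauchy's estimate, $\xi\mapsto\omega+\zeta(\varepsilon,\xi)$ is a $\frac13$-contraction of the closed ball of radius $\delta\lambda/4$ about $\omega$. Its fixed point $\xi_\varepsilon$ is holomorphic in $\varepsilon$ and real for real data. The map $\Phi_\varepsilon=\Phi(\varepsilon,\xi_\varepsilon)$ puts $H_{\xi_\varepsilon}$ in the required form. At $\varepsilon=0$ we have $\xi_\varepsilon=\omega$ and $\Phi_\varepsilon=\id$, so the Schwarz lemma gives \eqref{eq:close}.

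Finally, write $\Phi_\varepsilon(\theta,0)=(\theta+u(\theta),v(\theta))$. For real data and real $\theta$, Cauchy's estimate gives $\|Du\|\le C\kappa^2\le1/2$. The torus is therefore the graph of $v\circ(\id+u)^{-1}$. The associated one-form is closed because $\Phi_\varepsilon$ is symplectic.
\end{proof}

\section{Systems of interacting particles: proof of Theorems \ref{thm:A} and \ref{thm:C}}\label{sec:particles}

\subsection{Proof of Theorem \ref{thm:A}}
Apply Theorems \ref{thm:main} and \ref{thm:freq} with $w=m$ and $\delta=1/20$. Let $\xi^*$ be any sequence with values in $\{a+\lambda/3,\ a+2\lambda/3\}$. We obtain a parameter $\xi$ with $|\xi-\xi^*|_\infty<\lambda/10$ for which $H_\xi$ has a KAM torus. This parameter lies in $[a,b]^\N$, and different sequences $\xi^*$ give different parameters. The estimates follow from \eqref{eq:close}. \qed

\begin{rem}[Finitely many particles]
The proofs also apply to $n\ge2$ particles. Consider \eqref{eq:rot} with equal masses $1/n$, and take $w_j=n^{-2}\log^{-40}(n+2)$ for $j\le n$ and $w_j=0$ otherwise, so that $\Sigma(w)\le1$. KAM tori with $\operatorname{Lip}u\le1/2$ and velocities in a given bounded interval then exist for $0<\varepsilon\le c'/(n\log^{40}n)$. By \eqref{eq:nec}, they do not exist for $\varepsilon>C'/n$. The constants $c',C'$ depend only on the interval.
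\end{rem}

\subsection{Proof of Theorem \ref{thm:C}}
We follow the reduction in \cite[Section 9]{DFP}. Put $\sigma=\min(1,\sigma_*/2)$. The vectors $\xi_j^0$ are bounded by Cauchy's estimate, so we can choose $a<b$ with $\xi^0\in\mathcal I^\N$. Let $C$ be the exponent in \eqref{eq:eps0}, and fix an integer $k>C+2$. Below, $c'$ and $C'$ do not depend on $j$, $\delta$ or $\varepsilon$.

We use the Birkhoff normal form at a Diophantine torus (see \cite{AKN}). Finitely many averaging steps give a real-analytic symplectic change of the variables $(\varphi_j,I_j)$, equal to the identity on $\{I_j=0\}$, after which
\[
h_j=\bar h_j(I_j)+O(|I_j|^k),\qquad\bar h_j(I_j)=\langle\xi_j^0,I_j\rangle+\tfrac12\langle A_jI_j,I_j\rangle+O(|I_j|^3)
\]
on $\{|\operatorname{Im}\varphi_j|<\sigma,\ |I_j|<c'\}$. The bounds depend only on $N,k,\gamma,\tau,\rho_*,\sigma_*$ and the common bound for the $h_j$, so they are uniform in $j$. The transformed $V_{ij}$ remain uniformly bounded.

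Let $\delta$ be small, and put $\rho=\delta$. Take $w=tm$, where $t>0$ is so small that $\delta^{-C}\Sigma(w)\le1$. Then $\varepsilon_0\ge c'\delta^{C+2}$. By Theorem \ref{thm:freq}, there are uncountably many $\omega\in\mathcal O$ with $|\omega-\xi^0|_\infty<\delta\lambda$. Fix one of them.

For $\xi\in O$, the twist condition in \eqref{eq:P1} gives a holomorphic solution $I_j(\xi_j)$ of $\nabla\bar h_j(I_j)=\xi_j$, with $|I_j(\xi_j)|\le C'\delta$. Substitute $I_j=I_j(\xi_j)+J_j$. Up to a constant, the Hamiltonian becomes $\xi\cdot J+P_h+P'$, where
\[
P_h=\sum_jm_j\big(\bar h_j(I_j(\xi_j)+J_j)-\bar h_j(I_j(\xi_j))-\langle\xi_j,J_j\rangle\big).
\]
The $j$-th term of $P_h$ is $O(|J_j|^2)$ and is bounded by $C'\delta^2m_j$. The one-body terms of $P'$ are bounded by $C'\delta^km_j$, and its two-body terms by $C'|\varepsilon|m_im_j$.

First choose $\delta$ so small that $C'\delta^2\le1$ and $C'\delta^k\le\varepsilon_0/2$. Then let $\varepsilon$ satisfy $C'|\varepsilon|\le t\varepsilon_0/2$. Both $P_h$ and $\widetilde P=2P'/\varepsilon_0$ now belong to $\mathcal P_{w,\rho,\sigma}$. Theorem \ref{thm:main}, with coupling constant $\varepsilon_0/2$, gives a real parameter $\xi$ and an invariant torus with frequency $\omega$.

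Every real value of $\xi$ describes the same Hamiltonian \eqref{eq:coupling} in different coordinates, so this torus is invariant for \eqref{eq:coupling}. It lies in $\{\sup_j|I_j|\le C'\delta\}$, and we may take $C'\delta<r$. Different frequencies give different tori. \qed

\end{document}
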